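\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[round,comma]{natbib}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand\Z{\mathbf Z}
\newcommand\N{\mathbf N}
\newcommand\Q{\mathbf Q}
\newcommand\R{\mathbf R}
\newcommand\F{\mathbf F}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\floor[1]{\lfloor#1\rfloor}
\newcommand\ceil[1]{\lceil#1\rceil}

\title[A sign-free Barvinok algorithm]{A sign-free Barvinok algorithm\\
  based on partitions into progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that lattice points in fixed dimension can be counted without any
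  cancellation.  The lattice points of a rational polytope can be partitioned,
  in polynomial time, into proper generalized arithmetic progressions of
  bounded rank.  If the pieces may be injective images of products of
  simplices, then $O(m^{\floor{d/2}}L^{d-1})$ pieces suffice for $m$
  inequalities with $L$-bit coefficients in dimension~$d$, and the exponent
  of~$L$ is optimal.  Hence the generating function has a circuit of polynomial
  size that only adds and multiplies.  Polynomial-size partitions also exist
  for the integer projections of Barvinok and Woods.
\end{abstract}

\maketitle

\section{Introduction}

\textsc{Three decades} after its publication, the algorithm of \citet{bar} is
still the standard way to count the lattice points of a rational polytope in
fixed dimension.  It is the core of the packages LattE \citep{latte} and
\texttt{barvinok} \citep{verd}.  Its output, a short rational generating
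function, has also become a data structure in its own right: \citet{bw} used it
to encode integer projections, Hilbert bases, test sets and numerical
semigroups.

The algorithm works by cancellation.  It replaces the polytope by unbounded
cones and writes each cone as a signed sum of unimodular cones.  The count is
then extracted from a sum of rational functions, each of which has a pole at the
point of evaluation.  Later versions have removed some of this cancellation.
\citet{koeppe} shifts the cones so that no lattice point lies on a proper face,
which makes inclusion-exclusion over faces unnecessary, and he stops the
decomposition at cones of low index.  \citet{kv} avoid the faces by using
half-open cones.  \citet{xz} replace the cone decomposition by constant-term and
partial-fraction methods.

All of these methods still subtract and divide.  For cones there is a good
reason, stressed by \citet{koeppe}: triangulations into unimodular cones can be
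exponentially large, already in the plane.  As a result, the known formulas tell
us how many lattice points there are, but they do not break the set of these
points into simple parts.

\bigbreak

In this paper we show that cancellation can be avoided altogether.  Fix~$d$, and
let $P\subset\R^d$ be a polytope given by $m$ inequalities with $L$-bit integer
coefficients.  We \emph{partition} $P\cap\Z^d$, in polynomial time, into
\[
  O\bigl(m^{\floor{d/2}}L^{d-1}\bigr)
\]
sets that we call progressions (Theorem~\ref{th:main}).  Each of them is an
injective affine image of the lattice points in a product of dilated standard
simplices, of total dimension at most $2d-1$.  The number of lattice points
of~$P$ is therefore a short sum of products of binomial coefficients, and every
lattice point is counted exactly once.  At the price of a larger polynomial, the
pieces can be taken to be proper generalized arithmetic progressions.

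The exponent $d-1$ is best possible.  It is also smaller than the exponent, of
order $d\ln d$, in the published bounds for the signed algorithm (see
\citealp[Chapter~16]{barbook}, and the survey in \citealp{grib}).  Since the
formula has neither signs nor denominators, the generating function of~$P$ can
be evaluated with polynomially many operations in any commutative semiring.  The
proof uses neither Barvinok's decomposition nor Brion's theorem nor residues.

Approximate statements of this kind are well known.  The discrete John theorem
\citep{bv,tv} places the lattice points of a symmetric convex body between two
generalized arithmetic progressions.  \citet{chkm}, following \citet{hl}, cut a
polytope into cells on which every slack varies by a bounded factor.  They use
the cells to bound the number of vertices of the integer hull and to count
approximately.  \citet{gr} use such cells to cover the lattice points by
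polynomially many overlapping parallelepipeds.  Exact sign-free formulas of
polynomial size can be obtained in the plane from the Euclidean algorithm.  They
are also known for special families with a fixed constraint matrix, such as
Schur polynomials in a fixed number of variables \citep{fgns}.  We know of no
earlier one for general polytopes in any dimension $d\geq3$.

We, too, start from cells with nearly constant ratios of slacks.  The difficulty
is to turn a cover into a partition, because the difference of two simple
polytopes can be as complicated as~$P$ itself.  To deal with this, we round the
facet normals of each cell to vectors with bounded coordinates in a
\emph{frame}, that is, a lattice basis whose vectors have been stretched by
powers of two.  Overlapping cells must receive compatible frames.  Basis
reduction alone does not achieve this, since two nearly equal norms can have
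reduced bases that differ by an arbitrarily large shear.  Our main tool is a
rule, based on pivoting modulo~$2$, that does achieve it.  The irrational shift
of \citet{bs} and \citet{koeppe} keeps all lattice points away from the
boundary, so that the original facets never have to be used.

In Section~\ref{sec:prog} we define progressions.  In Section~\ref{sec:height}
we decompose systems of low height, which play the role that cones of low index
play in K\"oppe's algorithm.  The frames are constructed in
Section~\ref{sec:frames} and the cells in Section~\ref{sec:cover}.
Section~\ref{sec:algo} contains the algorithm and its consequences.  Finally, in
Section~\ref{sec:proj}, we extend the result to integer projections.  This gives
polynomial-size partitions of Hilbert bases, of the gaps of numerical
semigroups, and of Scarf's neighbors.

\section{Signed decompositions and progressions}
\label{sec:prog}

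Throughout the paper the dimension~$d$ is fixed.  The constants in $O(\cdot)$
depend only on~$d$ and on other quantities that are declared to be fixed.  We
write $X\asymp Y$ if $X=O(Y)$ and $Y=O(X)$, and $\N=\{0,1,2,\dots\}$.  The
\emph{generating function} of a finite set $S\subset\Z^d$ is
$g_S(z)=\sum_{x\in S}z^x$, where $z^x=z_1^{x_1}\cdots z_d^{x_d}$.  For a
polytope~$P$ we write $g_P$ for $g_{P\cap\Z^d}$.  \citet{bar} computes, in
polynomial time, a formula
\begin{equation}
  \label{eq:signed}
  g_P(z)=\sum_{i\in I}\epsilon_i
  \frac{z^{a_i}}{\prod_{j=1}^d(1-z^{b_{ij}})},
  \qquad \epsilon_i\in\{\pm1\}.
\end{equation}

The standard example for the need of signs is the cone spanned by $(0,1)$ and
$(n,1)$.  A triangulation into unimodular cones must use all the vectors $(j,1)$
with $0\leq j\leq n$, so it has at least $n$ cones.  Nevertheless, the lattice
points with $0\leq x_1<nx_2$ and $x_2\leq n$ have a very simple description.
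Each of them can be written in exactly one way as
\[
  (x_1,x_2)=(n\xi_0+\theta,\ \xi_0+\xi_1+1),
  \qquad \xi_0,\xi_1,\theta\in\N,\quad \xi_0+\xi_1<n,\quad \theta<n.
\]
The description uses three parameters for a planar set.  Allowing more
parameters than dimensions is what makes a sign-free theory possible.

For $k\geq1$ and $n\in\N$, let
$\Delta_k(n)=\{\,\xi\in\N^{k+1}:\xi_0+\dots+\xi_k=n\,\}$.

\begin{definition}
  A \emph{progression} is a set
  \begin{equation}
    \label{eq:prog}
    G=\Bigl\{\,a+\sum_{i=1}^s\sum_{j=0}^{k_i}\xi_{ij}b_{ij}:
    \xi_i\in\Delta_{k_i}(n_i)\text{ for }i=1,\dots,s\,\Bigr\},
  \end{equation}
  with $a,b_{ij}\in\Z^d$, such that different choices of $(\xi_1,\dots,\xi_s)$
  give different points.  Its \emph{rank} is $k_1+\dots+k_s$.  A single point is
  a progression of rank~$0$.  If all $k_i=1$, we call $G$ a \emph{box}.
\end{definition}

Thus a box is a set $\{\,a'+\sum_i\xi_ib'_i:0\leq\xi_i\leq n_i\,\}$ in which all
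the sums are distinct.  In additive combinatorics this is called a proper
generalized arithmetic progression.  If an integer affine map is injective on a
progression, then the image is a progression with the same parameters.  Writing
$h_n$ for the complete homogeneous symmetric polynomial of degree~$n$, we have
\begin{equation}
  \label{eq:gG}
  g_G(z)=z^a\prod_{i=1}^s h_{n_i}\bigl(z^{b_{i0}},\dots,z^{b_{ik_i}}\bigr)
  \qquad\text{and}\qquad
  |G|=\prod_{i=1}^s\binom{n_i+k_i}{k_i}.
\end{equation}

\section{Systems of low height}
\label{sec:height}

We first identify a class of polytopes that split into boundedly many
progressions.  The elimination procedure below is a familiar one
\citep[compare][]{pugh}, and the sets that it produces are close to the chimney
polytopes of \citet{hpps}.  The point is that its cost can be bounded even when
the coefficients are huge.

\begin{lemma}[Stacking lemma]
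  \label{lemma:stack}
  Let $G\subset\Z^{d-1}$ be a progression of rank~$r$.  Let $\ell$ and $u$ be
  affine functions with integer coefficients such that $\ell\leq u$ on~$G$.
  Then
  \[
    \{\,(x_1,y)\in\Z\times G:\ell(y)\leq x_1<u(y)\,\}
  \]
  is a disjoint union of at most $r+1$ progressions of rank at most $r+2$.  If
  $G$ is a box, then each of them has at most one factor $\Delta_2$, and all of
  its other factors are of type~$\Delta_1$.
\end{lemma}

\begin{proof}
  In the parameters of~\eqref{eq:prog} we have
  $u-\ell=w_0+\sum_{i,j}w_{ij}\xi_{ij}$ with integers $w_0$ and $w_{ij}$.  Using
  $\sum_j\xi_{ij}=n_i$, we can arrange that $\min_jw_{ij}=0$ for every~$i$.
  Then at most $r$ of the $w_{ij}$ are nonzero, and $w_0$ is the minimum of
  $u-\ell$ on~$G$, so $w_0\geq0$.

  Cut the interval $[\ell,u)$ into consecutive intervals, one of length $w_0$
  and one of length $w_{ij}\xi_{ij}$ for each nonzero $w_{ij}$, in a fixed
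  order.  The left end of each interval is an integer affine function of~$\xi$.
  This cuts our set into at most $r+1$ parts; we discard the empty ones.

  The first part is parametrized by $\xi$ and an integer $0\leq\theta<w_0$.
  This adds one factor $\Delta_1(w_0-1)$.  In the part belonging to $(i,j)$, the
  distance of $x_1$ from the left end can be written uniquely as
  \[
    w_{ij}\eta+\theta\qquad\text{with}\quad
    0\leq\eta<\xi_{ij},\quad 0\leq\theta<w_{ij}.
  \]
  Replacing the coordinate $\xi_{ij}$ by the two coordinates $\eta$ and
  $\xi_{ij}-1-\eta$ is an affine bijection from the pairs $(\xi_i,\eta)$ to
  $\Delta_{k_i+1}(n_i-1)$.  The parameter $\theta$ adds a factor
  $\Delta_1(w_{ij}-1)$.  In both cases the parametrization is injective, because
  $y$ determines $\xi$, and then $x_1$ determines the new parameters.
\end{proof}

\begin{lemma}
  \label{lemma:triangle}
  The set $\Delta_2(n)$ is a disjoint union of $O(\log(n+2))$ boxes of rank at
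  most~$3$.
\end{lemma}

\begin{proof}
  Put $N=n+2$.  The map $\xi\mapsto(\xi_0,\xi_0+\xi_1+1)$ identifies
  $\Delta_2(n)$ with the integer pairs $0\leq u<v<N$.  Group these pairs by the
  highest binary digit~$i$ in which $u$ and $v$ differ.  Then
  \[
    u=2^{i+1}p+u',\qquad v=2^{i+1}p+2^i+v',\qquad 0\leq u',v'<2^i.
  \]
  The pairs with $p<\floor{N/2^{i+1}}$ form a box in $(p,u',v')$.  Those with
  $p=\floor{N/2^{i+1}}$ form a box in $(u',v')$.  Either set may be empty.
\end{proof}

Let $e_1\geq\dots\geq e_d\geq0$ be integers.  We say that an inequality has
\emph{height at most~$H$} with respect to $(e_1,\dots,e_d)$ if it has the form
\begin{equation}
  \label{eq:height}
  \sum_{j=1}^d\alpha_j\,2^{-e_j}x_j\leq\beta
  \qquad\text{with}\quad \alpha\in\Z^d,\quad\norm\alpha_\infty\leq H,
  \quad\beta\in\Q.
\end{equation}
There is no restriction on the size of $\beta$ or of the~$e_j$.

\begin{proposition}
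  \label{prop:height}
  Let $d$, $M$ and $H$ be fixed.  Let $Q\subset\R^d$ be a polytope defined by at
  most $M$ inequalities of height at most~$H$ with respect to
  $(e_1,\dots,e_d)$.  Then $Q\cap\Z^d$ can be partitioned into
  \begin{enumerate}[\rm(i)]
  \item $O(1)$ progressions of rank at most $2d-1$, and also into
  \item $O(\log^{d-1}(2+|Q\cap\Z^d|))$ boxes of rank at most $3d-2$.
  \end{enumerate}
  This takes time polynomial in $e_1$ and in the encoding length of the
  right-hand sides.
\end{proposition}

\begin{proof}
  We use induction on~$d$, for all $M$ and~$H$.  For $d=1$ the set is an
  interval.  Let $d\geq2$ and $Q\neq\emptyset$, and put $q=H!$.  We treat each
  of the $q^{d-1}$ residue classes of $(x_2,\dots,x_d)$ modulo~$q$ separately,
  and substitute $x_j=qy_j+r_j$ for $j\geq2$.

  An inequality with $\alpha_1=0$ becomes an inequality in~$y$ of height at most
  $qH$ with respect to $(e_2,\dots,e_d)$.  An inequality with $\alpha_1\neq0$
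  becomes a lower or an upper bound for $x_1$ of the form
  \begin{equation}
    \label{eq:bound}
    \gamma_0+\sum_{j=2}^d\gamma_j\,2^{e_1-e_j}y_j,
    \qquad \gamma_j=-q\alpha_j/\alpha_1\in\Z,\quad|\gamma_j|\leq qH.
  \end{equation}
  The coefficients of the $y_j$ are integers because $e_1\geq e_j$.  Hence we
  may round $\gamma_0$ up in the lower bounds and down in the upper bounds
  without changing the integer solutions.  Bounds of both kinds occur, since $Q$
  is bounded.  We fix an order on them.

  For a lower bound $\ell$ and an upper bound~$u$, let $Y_{\ell,u}$ be the
  polyhedron of all~$y$ that satisfy
  \begin{itemize}
  \item the inequalities not involving $x_1$, and $\ell\leq u$;
  \item $\ell\geq\ell'+1$ for all earlier, and $\ell\geq\ell'$ for all later
    lower bounds~$\ell'$;
  \item $u\leq u'-1$ for all earlier, and $u\leq u'$ for all later upper
    bounds~$u'$.
  \end{itemize}
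  These are at most $M$ inequalities.  After dividing the comparisons of
  bounds by~$2^{e_1}$, we see from~\eqref{eq:bound} that all of them have height
  at most $2qH$ with respect to $(e_2,\dots,e_d)$.  The polyhedron $Y_{\ell,u}$
  is bounded, because $(\ell(y),y)$ gives a point of~$Q$ for each of its
  points~$y$.

  The sets $Y_{\ell,u}\cap\Z^{d-1}$ partition the set of all~$y$ that extend to
  an integer solution.  For $y$ in such a set, the possible values of~$x_1$ are
  the integers with $\ell(y)\leq x_1<u(y)+1$.  We apply the induction hypothesis
  to $Y_{\ell,u}$ and then Lemma~\ref{lemma:stack}.  This raises the rank by at
  most~$2$ and proves~(i).

  For~(ii), we start from boxes and split the factor $\Delta_2(n)$, if there is
  one, by Lemma~\ref{lemma:triangle}.  Here $n\leq|Q\cap\Z^d|$, and the rank
  grows by at most~$3$ in each dimension.  All steps are explicit and take
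  polynomial time.
\end{proof}

\section{Construction of stable frames}
\label{sec:frames}

A \emph{frame} is a matrix
\[
  C=(2^{e_1}b_1,\dots,2^{e_d}b_d),
\]
where $b_1,\dots,b_d$ is a basis of $\Z^d$ and $e_1\geq\dots\geq e_d=0$ are
integers.  An inequality has \emph{height at most $H$ in~$C$} if it has the form
$\langle\alpha,C^{-1}x\rangle\leq\beta$ with $\alpha\in\Z^d$ and
$\norm\alpha_\infty\leq H$.  In the coordinates $x=\sum_jx_jb_j$ this is exactly
the form~\eqref{eq:height}, so Proposition~\ref{prop:height} applies to such
inequalities.

We now attach a frame to every Euclidean norm.  The first property below allows
us to approximate any linear form by one of low height.  The second property
says that low height is preserved when we pass to a comparable norm.

\begin{lemma}[Frame lemma]
  \label{lemma:frame}
  There is a polynomial-time algorithm that, given the rational Gram matrix of a
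  Euclidean norm $\norm\cdot$ on $\R^d$, computes a frame~$C$ and a rational
  number $\rho>0$ with the following properties.
  \begin{enumerate}[\rm(i)]
  \item We have $\norm{Cu}\asymp\rho\norm u_\infty$ for all $u\in\R^d$.
  \item Let $\kappa\geq1$ be fixed, and let $C'$ be the frame of a norm
    $\norm\cdot'$ with
    $\kappa^{-1}\norm\cdot\leq\norm\cdot'\leq\kappa\norm\cdot$.  Then there is a
    positive integer $q=O(1)$ such that $q\,C'^{-1}C$ is an integer matrix with
    entries of size $O(1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  \emph{A reduced basis.}  The algorithm of \citet{lll} gives a basis
  $g_1,\dots,g_d$ of $\Z^d$ such that $\prod_j\norm{g_j}$ is at most
  $2^{d(d-1)/4}$ times the determinant of the lattice, measured in the given
  norm.  By Cramer's rule and Hadamard's inequality,
  \begin{equation}
    \label{eq:reduced}
    \Bigl\lVert\sum_jx_jg_j\Bigr\rVert\asymp\max_j|x_j|\,\norm{g_j}
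    \qquad\text{for all }x\in\R^d.
  \end{equation}
  Reorder the basis so that $\norm{g_1}\leq\dots\leq\norm{g_d}$.  Let $\rho$ be
  the largest power of two that does not exceed $\norm{g_d}$, and put
  $e_j=\floor{\log_2(\norm{g_d}/\norm{g_j})}$.  Then $e_1\geq\dots\geq e_d=0$
  and $\norm{2^{e_j}g_j}\asymp\rho$.

  \smallbreak
  \emph{Pivots.}  For a subspace $W\subseteq\F_2^d$, let $I(W)$ be the set of
  positions that occur as the position of the first nonzero entry of a vector
  in~$W$.  By Gaussian elimination, $|I(W)|=\dim W$, and the projection of $W$
  onto the coordinates in $I(W)$ is bijective.  Moreover, $W\subseteq W'$
  implies $I(W)\subseteq I(W')$.  Let $I_j=I(W_j)$, where $W_j$ is spanned by
  $g_1,\dots,g_j$ modulo~$2$.  Then $I_j=\{\pi(1),\dots,\pi(j)\}$ for a
  permutation~$\pi$.  Define
  \[
    E_{\pi(j)}=e_j\qquad\text{and}\qquad
    \Lambda=2^{E_1}\Z\times\dots\times2^{E_d}\Z\subseteq\Z^d.
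  \]

  \smallbreak
  \emph{The frame.}  We construct, for $j=1,\dots,d$, vectors
  \begin{equation}
    \label{eq:bj}
    b_j=g_j+\sum_{i<j}\mu_{ij}g_i
    \qquad\text{with}\quad\mu_{ij}\in\Z,\quad0\leq\mu_{ij}<2^{e_i-e_j},
    \quad2^{e_j}b_j\in\Lambda.
  \end{equation}
  Take $b_1=g_1$, and let $j\geq2$.  The rows $I_{j-1}$ of the matrix
  $(g_1,\dots,g_{j-1})$ form a square matrix with odd determinant.  So we can
  find a vector $b\in g_j+\sum_{i<j}\Z g_i$ whose coordinates in $I_{j-1}$ are
  divisible by~$2^{e_1}$.  Since $e_i\leq e_j$ for $i\geq j$, we have
  $2^{e_j}b\in\Lambda$.

  Now, for $i=j-1,\dots,1$ in turn, subtract from $b$ the integer multiple of
  $2^{e_i-e_j}b_i$ that brings the coefficient of $g_i$ into
  $[0,2^{e_i-e_j})$.  This does not affect the coefficients already treated.  It
  changes $2^{e_j}b$ by a multiple of $2^{e_i}b_i\in\Lambda$.  The resulting
  vector is~$b_j$.

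  The $b_j$ form a basis of $\Z^d$; let $C$ be the frame with columns
  $2^{e_j}b_j$.  These columns lie in~$\Lambda$, and $|\det C|=2^{e_1+\dots+e_d}$
  is the index of~$\Lambda$.  Therefore
  \begin{equation}
    \label{eq:diagonal}
    C\Z^d=\Lambda.
  \end{equation}

  \smallbreak
  \emph{Part (i).}  By~\eqref{eq:bj} we have
  $C=(2^{e_1}g_1,\dots,2^{e_d}g_d)\,U$, where $U$ is unitriangular with entries
  in $[0,1]$.  The entries of $U^{-1}$ are then bounded as well, and (i) follows
  from~\eqref{eq:reduced}.

  \smallbreak
  \emph{Part (ii).}  We mark the data of the second norm by primes.  One of
  $g'_1,\dots,g'_j$ has a nonzero integer coefficient at some $g_i$ with
  $i\geq j$.  Hence $\norm{g_j}=O(\norm{g'_j}')$ by~\eqref{eq:reduced}, and by
  symmetry $\norm{g_j}\asymp\norm{g'_j}'$.  Thus
  \begin{equation}
    \label{eq:close}
    \rho\asymp\rho'\qquad\text{and}\qquad|e_j-e'_j|=O(1)\quad\text{for all }j.
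  \end{equation}
  Next we claim that
  \begin{equation}
    \label{eq:gap}
    I_l\neq I'_l\qquad\text{implies}\qquad e_l-e_{l+1}=O(1).
  \end{equation}
  Indeed, if $g'_1,\dots,g'_l$ lie in the linear span of $g_1,\dots,g_l$, then
  the two families generate the same lattice, because each is part of a basis
  of~$\Z^d$.  In this case $I_l=I'_l$.  Otherwise one of $g'_1,\dots,g'_l$ has a
  nonzero coefficient at some $g_i$ with $i>l$.  Then
  $\norm{g_{l+1}}=O(\norm{g'_l}')=O(\norm{g_l})$, which proves~\eqref{eq:gap}.

  Consider a position $i=\pi(j)=\pi'(j')$.  For
  $\min(j,j')\leq l<\max(j,j')$, it belongs to exactly one of $I_l$ and~$I'_l$.
  By~\eqref{eq:gap} we get $|e_j-e_{j'}|=O(1)$, and so by~\eqref{eq:close}
  \[
    |E_i-E'_i|=|e_j-e'_{j'}|=O(1).
  \]
  Hence $q\Lambda\subseteq\Lambda'$ for a bounded power of two~$q$.
  By~\eqref{eq:diagonal}, the matrix $q\,C'^{-1}C$ is integral.  Finally, (i)
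  for the two norms gives
  $\norm{C'^{-1}Cu}_\infty\asymp(\rho/\rho')\norm u_\infty\asymp\norm u_\infty$,
  so its entries are bounded.
\end{proof}

\section{Construction of the cells}
\label{sec:cover}

From now on, $P=\{\,x\in\R^d:Ax\leq b\,\}$ is a nonempty polytope, where
$A\in\Z^{m\times d}$ and $b\in\Z^m$ have entries of absolute value less
than~$2^L$.  We first pass to simplices whose lattice points are not too close
to the boundary.  The shifting vector is the one of \citet{koeppe}.

\begin{lemma}[Irrational triangulation]
  \label{lemma:irr}
  In polynomial time one can compute an integer $N=O(L)$ and
  $O(m^{\floor{d/2}})$ full-dimensional simplices~$T$, with rational vertices of
  encoding length $O(L)$, such that
  \begin{enumerate}[\rm(i)]
  \item the sets $T\cap\Z^d$ partition $P\cap\Z^d$;
  \item all barycentric coordinates of a lattice point of $T$ are at
    least~$2^{-N}$.
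  \end{enumerate}
\end{lemma}

\begin{proof}
  The polytope $P'=\{\,x:Ax\leq b+\frac12\mathbf1\,\}$ is full-dimensional.  Its
  bottom-vertex triangulation uses no new vertices, has $O(m^{\floor{d/2}})$
  simplices, and can be computed in polynomial time \citep{clarkson}.  Every
  facet of one of these simplices lies in a hyperplane
  $\langle c,x\rangle=\gamma$, where $c\neq0$ and $\gamma$ are integral and have
  $O(L)$ bits.  Choose an integer $R=2^{O(L)}$ such that all entries of these
  vectors~$c$ and of~$A$ have absolute value at most $R/4$, and put
  $s=(R^{-1},\dots,R^{-d})$.  Every nonzero $c\in\Z^d$ with
  $\norm c_\infty\leq R/4$ satisfies
  \[
    R^{-d}\leq|\langle c,s\rangle|\leq\tfrac13.
  \]
  For the lower bound, note that the first nonzero term dominates the others and
  that the sum is a multiple of~$R^{-d}$.

  We translate $P'$ and all the simplices by~$s$.  By the upper bound, $P'+s$
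  has the same lattice points as~$P$.  For every $x\in\Z^d$ and each of the
  hyperplanes we have $|\langle c,x-s\rangle-\gamma|\geq R^{-d}$.  So no lattice
  point lies on the boundary of a translated simplex, which gives~(i).  A
  barycentric coordinate is the quotient of such a number by the value of the
  same expression at the opposite vertex.  That value is at most $2^{O(L)}$,
  which gives~(ii).
\end{proof}

Fix one of these simplices~$T$.  Let $p_0,\dots,p_d$ be its vertices, let
$\lambda_0,\dots,\lambda_d$ be its barycentric coordinates, and let
$\bar\lambda_i$ be the linear part of the affine function~$\lambda_i$.  A
\emph{label} is a pair $(v,t)$ with $v\in\{0,\dots,d\}$ and
$t=(t_0,\dots,t_d)\in\{0,\dots,N\}^{d+1}$, such that $t_v=0$ and $t_i=0$ for at
least one $i\neq v$.  The number of labels is at most
\begin{equation}
  \label{eq:labels}
  d(d+1)(N+1)^{d-1}=O(L^{d-1}).
\end{equation}
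Let $C_t$ and $\rho_t$ be the output of Lemma~\ref{lemma:frame} for the norm
\[
  \norm u_t=\Bigl(\sum_{i=0}^d\bigl(2^{t_i}\bar\lambda_i(u)\bigr)^2\Bigr)^{1/2}.
\]
The cell with label $(v,t)$ will be a truncated cone with apex~$p_v$, on which
the numbers $2^{t_i}\lambda_i$ for $i\neq v$ agree up to a constant factor.
Using cones, rather than cells on which each $\lambda_i$ is nearly constant,
saves a factor of~$L$.

\begin{lemma}[Covering lemma]
  \label{lemma:cover}
  For every label $(v,t)$ one can compute, in polynomial time, a polytope
  $Q_{v,t}\subseteq T$ defined by $d^2+1$ inequalities of height $O(1)$
  in~$C_t$, such that
  \begin{enumerate}[\rm(i)]
  \item every lattice point of $T$ lies in some $Q_{v,t}$;
  \item if $Q_{v,t}$ and $Q_{v',t'}$ have a common lattice point, then
    $\norm{t-t'}_\infty\leq K$, where $K=\log_2(64(d+1)^2)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
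  \emph{Construction.}  Put $\theta=1/(4(d+1))$ and $\varepsilon=\theta/4$.  For
  the label $(v,t)$, define the linear forms
  \[
    f_i=2^{t_i}\bar\lambda_i\quad(i\neq v),\qquad
    f_v=-\bar\lambda_v=\sum_{i\neq v}2^{-t_i}f_i,
  \]
  and let $F(u)=\max_{i\neq v}|f_i(u)|$.  Then $F(u)\asymp\norm u_t$.  For
  $u=x-p_v$ we have $f_i(u)=2^{t_i}\lambda_i(x)$ for $i\neq v$, and
  $f_v(u)=1-\lambda_v(x)$.

  Write $f_i(u)=\langle\varphi_i,C_t^{-1}u\rangle$ for $i=0,\dots,d$.  Since
  $|f_i(u)|\leq\norm u_t$, Lemma~\ref{lemma:frame}(i) gives
  $\norm{\varphi_i}_\infty=O(\rho_t)$.  Let $\delta>0$ be a small rational
  constant.  Round the entries of $\varphi_i$ to the nearest multiples of
  $\delta\rho_t$, and call the resulting linear form~$\tilde f_i$.  Again by
  Lemma~\ref{lemma:frame}(i), the error at~$u$ is at most
  $d\delta\rho_t\norm{C_t^{-1}u}_\infty=O(\delta F(u))$.  We fix~$\delta$,
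  depending only on~$d$, such that
  \begin{equation}
    \label{eq:error}
    |\tilde f_i(u)-f_i(u)|\leq\varepsilon F(u)
    \qquad\text{for all }u\in\R^d\text{ and }i=0,\dots,d.
  \end{equation}
  Let $Q_{v,t}$ be the set of all $x=p_v+u$ with
  \begin{equation}
    \label{eq:cell}
    \tilde f_i(u)\leq3\tilde f_j(u)\quad\text{for all }i,j\neq v,
    \qquad\tilde f_v(u)\leq1-2\theta.
  \end{equation}
  The case $i=j$ is included.  After division by $\delta\rho_t$, these $d^2+1$
  inequalities have height $O(1)$ in~$C_t$.

  \smallbreak
  \emph{Containment in $T$.}  Let $x=p_v+u\in Q_{v,t}$; we omit the
  argument~$u$.  The inequalities with $i=j$ say that $\tilde f_i\geq0$.  Some
  $i\neq v$ has $|f_i|=F$, and then $\tilde f_i\geq(1-\varepsilon)F$.  Hence
  \begin{equation}
    \label{eq:comparable}
    F\geq f_j\geq\Bigl(\frac{1-\varepsilon}3-\varepsilon\Bigr)F\geq\frac F4
    \qquad\text{for all }j\neq v.
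  \end{equation}
  Since $t_j=0$ for some $j\neq v$, it follows that $f_v\geq F/4$.  Therefore
  $\tilde f_v\geq(1-\theta)f_v$, and
  $f_v\leq(1-2\theta)/(1-\theta)\leq1-\theta$.  We conclude that
  \begin{equation}
    \label{eq:apex}
    \lambda_v(x)\geq\theta,
  \end{equation}
  and that all the other barycentric coordinates are nonnegative.  So $x\in T$.

  \smallbreak
  \emph{Part (i).}  Let $x\in T\cap\Z^d$.  Choose $v$ such that $\lambda_v(x)$
  is largest, so that $\lambda_v(x)\geq4\theta$.  Let
  $\mu=\max_{i\neq v}\lambda_i(x)$.  Put $t_v=0$ and
  $t_i=\floor{\log_2(\mu/\lambda_i(x))}$ for $i\neq v$.  By
  Lemma~\ref{lemma:irr}(ii), the pair $(v,t)$ is a label.  At $u=x-p_v$ we have
  $\mu/2<f_i\leq\mu$ for $i\neq v$, and $F=\mu\leq1$.  By~\eqref{eq:error},
  \[
    \tilde f_i\leq(1+\varepsilon)\mu\leq3(\tfrac12-\varepsilon)\mu
    \leq3\tilde f_j
    \qquad\text{and}\qquad
    \tilde f_v\leq1-4\theta+\varepsilon\leq1-2\theta
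  \]
  for all $i,j\neq v$.  Thus $x\in Q_{v,t}$.

  \smallbreak
  \emph{Part (ii).}  Let $x$ be a lattice point of $Q_{v,t}$, so that all
  $\lambda_i=\lambda_i(x)$ are positive.  Let $\mu$ be the second largest of the
  numbers $\lambda_0,\dots,\lambda_d$, counted with multiplicity, and put
  $\sigma_i=\max(1,\mu/\lambda_i)$.  The numbers $\sigma_i$ depend only on~$x$.
  It suffices to prove that
  \begin{equation}
    \label{eq:sigma}
    \theta\sigma_i\leq2^{t_i}\leq(4/\theta)\sigma_i
    \qquad\text{for }i=0,\dots,d,
  \end{equation}
  because then $2^{|t_i-t'_i|}\leq4/\theta^2=2^K$.

  For $i=v$ we have $2^{t_v}=1$, and $1\leq\sigma_v\leq1/\theta$
  by~\eqref{eq:apex}.  For $i\neq v$, put $\mu_v=\max_{j\neq v}\lambda_j$.  Then
  $\mu_v\geq\mu\geq\min(\lambda_v,\mu_v)\geq\theta\mu_v$.
  By~\eqref{eq:comparable}, and since some $t_j$ with $j\neq v$ vanishes, both
  $\mu_v$ and $f_i$ lie in $[F/4,F]$.  So $2^{t_i}=f_i/\lambda_i$ lies between
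  $\mu/(4\lambda_i)$ and $(4/\theta)\mu/\lambda_i$.  Together with
  $2^{t_i}\geq1$, this proves~\eqref{eq:sigma}.
\end{proof}

\section{The sign-free algorithm}
\label{sec:algo}

We can now put the pieces together.

\begin{algorithm}[Sign-free Barvinok algorithm]
  \label{algo}
  \mbox{}\smallskip

  \noindent\emph{Input:} A nonempty polytope $P\subset\R^d$ given by integer
  inequalities.

  \noindent\emph{Output:} A partition of $P\cap\Z^d$ into progressions.
  \begin{enumerate}[\ 1.]
  \item Compute the simplices of Lemma~\ref{lemma:irr}.  Carry out steps 2 to~4
    for each of them.
  \item For every label $(v,t)$, compute the frame $C_t$ and the cell $Q_{v,t}$.
    Fix a linear order on the labels.
  \item For every label $(v,t)$, remove from $Q_{v,t}\cap\Z^d$ all cells
    $Q_{v',t'}$ with an earlier label and $\norm{t-t'}_\infty\leq K$.  Split the
    remainder into parts by prescribing, for each removed cell, the first of its
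    inequalities that is violated.
  \item Write each part in the lattice basis of $C_t$, and partition it by
    Proposition~\ref{prop:height}.
  \item Output all the progressions, in the original coordinates.
  \end{enumerate}
\end{algorithm}

\begin{theorem}
  \label{th:main}
  Let $d$ be fixed.  Let $P\subset\R^d$ be a polytope given by $m$ inequalities
  whose coefficients are integers of absolute value less than~$2^L$.  In
  polynomial time, $P\cap\Z^d$ can be partitioned into
  \begin{enumerate}[\rm(i)]
  \item $O(m^{\floor{d/2}}L^{d-1})$ progressions of rank at most $2d-1$, and
    also into
  \item $O(m^{\floor{d/2}}L^{2d-2})$ proper generalized arithmetic progressions
    of rank at most $3d-2$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We may assume that $P$ is nonempty, and we analyze Algorithm~\ref{algo} on one
  simplex~$T$.  By Lemma~\ref{lemma:cover}(ii), an earlier cell that is not
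  removed in step~3 has no lattice point in common with $Q_{v,t}$.  So the
  remainder consists of the lattice points for which $(v,t)$ is the first label
  whose cell contains them.  By Lemma~\ref{lemma:cover}(i), the remainders
  partition $T\cap\Z^d$.

  Only $O(1)$ cells are removed from $Q_{v,t}$, and each has $d^2+1$
  inequalities.  So the remainder is split into $O(1)$ parts.  Each part is
  described by the inequalities of $Q_{v,t}$ and by $O(1)$ inequalities of
  removed cells, some of them negated.

  We claim that all of these have height $O(1)$ in~$C_t$.  For a removed cell,
  the norms $\norm\cdot_t$ and $\norm\cdot_{t'}$ agree up to the factor~$2^K$.
  By Lemma~\ref{lemma:frame}(ii), the matrix $V=q\,C_{t'}^{-1}C_t$ is integral
  and bounded for some positive integer $q=O(1)$.  The inequality
  $\langle\alpha,C_{t'}^{-1}x\rangle\leq\beta$ is equivalent to
  \[
    \langle V^\top\alpha,\,C_t^{-1}x\rangle\leq q\beta,
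  \]
  which has height $O(1)$ in~$C_t$.  On lattice points the left-hand side takes
  values in $2^{-e_1}\Z$, where $e_1$ is the largest exponent of~$C_t$.  Hence
  the negation can also be written as a weak inequality of the same height.
  This proves the claim.

  Each part is therefore the set of lattice points of a polytope to which
  Proposition~\ref{prop:height} applies, with $M$ and $H$ depending only on~$d$.
  It splits into $O(1)$ progressions.  Since $|P\cap\Z^d|\leq2^{O(L)}$, it also
  splits into $O(L^{d-1})$ boxes.  Multiplying by the number~\eqref{eq:labels}
  of labels and by the number of simplices gives the stated bounds.  The Gram
  matrices have encoding length $O(L)$, so $e_1=O(L)$, and all steps run in
  polynomial time.
\end{proof}

By~\eqref{eq:gG}, the number $|P\cap\Z^d|$ is a sum of products of binomial
coefficients, one product for each piece.  The dependence on~$L$ in part~(i)
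cannot be improved.

\begin{proposition}
  \label{prop:optimal}
  Let $d\geq2$ and $r$ be fixed.  For arbitrarily large~$L$ there are polytopes
  $P\subset\R^d$, given by $O(1)$ inequalities with $L$-bit coefficients, such
  that $P\cap\Z^d$ is not a union of fewer than $cL^{d-1}$ progressions of rank
  at most~$r$.  Here $c>0$ depends only on $d$ and~$r$.
\end{proposition}

\begin{proof}
  \citet{bhl} construct such polytopes for which the convex hull of $P\cap\Z^d$
  has $\Omega(L^{d-1})$ vertices.  Each of these vertices is also a vertex of
  the convex hull of a progression that contains it.  The convex hull
  of~\eqref{eq:prog} has at most $\prod_i(k_i+1)\leq2^r$ vertices.
\end{proof}

Formula~\eqref{eq:signed} can only be evaluated where one can subtract and
divide, and only away from its poles.  Our formula has no such restrictions.

\begin{corollary}[Evaluation in semirings]
  \label{cor:semiring}
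  Let $P\subset\R_+^d$ be as in Theorem~\ref{th:main}.  In polynomial time one
  can construct a circuit that computes $g_P(z)$ from $0,1,z_1,\dots,z_d$ with
  $O(m^{\floor{d/2}}L^d)$ additions and multiplications.  Thus $g_P$ can be
  evaluated with this many operations at any point of any commutative semiring.
\end{corollary}

\begin{proof}
  Consider one progression~\eqref{eq:prog} of the partition, and drop the
  factors with $n_i=0$.  For each~$i$, subtract from the vectors
  $b_{i0},\dots,b_{ik_i}$ their coordinatewise minimum, and add $n_i$ times this
  minimum to~$a$.  This does not change~$G$.  Now all $b_{ij}$ are nonnegative,
  and $a$ is the coordinatewise minimum of~$G$, so it is nonnegative too.  Since
  $G\subseteq P$, the numbers $n_i$ and the entries of $a$ and the $b_{ij}$ are
  at most $2^{O(L)}$.

  The monomials in~\eqref{eq:gG} therefore need $O(L)$ multiplications.
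  \citet{fgns} give an explicit circuit for $h_n$ in $k$ variables with
  $O(k^2\log n)$ additions and multiplications.  So each progression costs
  $O(L)$ operations.
\end{proof}

Over the integers, at $z=\mathbf1$, this circuit counts the lattice points.
Over the semiring $(\max,+)$ the same circuit solves integer linear programs
on~$P$.

The theorem also applies to the cones that occur in Barvinok's algorithm.  Let
$v+B\R_+^d$ be a simplicial cone, where $v\in\Q^d$ and the integer matrix
$B=(b_1,\dots,b_d)$ have encoding length~$L$.  Its generating function is
\[
  \frac{g_{\Pi\cap\Z^d}(z)}{\prod_{j=1}^d(1-z^{b_j})},
  \qquad\text{where }\Pi=v+B[0,1)^d.
\]
\citet{koeppe} lists the points of $\Pi\cap\Z^d$ once the index $|\det B|$ is
low.  These points are the integer solutions of $2d$ inequalities with
$O(L)$-bit coefficients.  Theorem~\ref{th:main} thus writes the numerator as a
sum of $O(L^{d-1})$ terms~\eqref{eq:gG}, \emph{whatever the index is}.

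\section{Extension to projections}
\label{sec:proj}

The \emph{integer projection} of a rational polytope $P\subset\R^{d+l}$ is the
set
\[
  \{\,y\in\Z^d:(y,x)\in P\text{ for some }x\in\Z^l\,\}.
\]
\citet{bw} compute signed formulas for such sets and for their Boolean
combinations.  We show that the signs can be removed here as well.

\begin{theorem}
  \label{th:proj}
  Let $d$, $l$ and $s$ be fixed.  Let $S_1,\dots,S_s\subset\Z^d$ be the integer
  projections of given rational polytopes in $\R^{d+l}$.  Let $S$ be obtained
  from these sets by unions, intersections and differences.  In polynomial time,
  $S$ can be partitioned into proper generalized arithmetic progressions whose
  rank is bounded in terms of $d$, $l$ and~$s$.
\end{theorem}

We reduce this to Theorem~\ref{th:main} by the elimination method of
\citet{kannan}.  We use it in the following form, which combines the flatness
lemma and the partition theorem in Sections 2 and~3 of \citet{es}.  A
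\emph{partially open} polyhedron is one in which some inequalities may be
strict.

\begin{theorem}[\citealp{es}]
  \label{th:es}
  For fixed $l\geq1$ there are an integer $\omega$ and a polynomial-time
  algorithm with the following property.  The input is a rational matrix $A$
  with $l$ columns and a rational polyhedron $Q$ such that
  $P_b=\{\,x:Ax\leq b\,\}$ is a nonempty polytope for every $b\in Q$.  The
  algorithm partitions $Q$ into partially open polyhedra $Q_i$.  For each of
  them it finds a primitive vector $c_i\in\Z^l$ and a rational linear form
  $\beta_i$ such that, for all $b\in Q_i$,
  \begin{enumerate}[\rm(i)]
  \item $\beta_i(b)=\min\{\,\langle c_i,x\rangle:x\in P_b\,\}$;
  \item if $P_b$ contains a lattice point, then it contains one with
    $\langle c_i,x\rangle\leq\beta_i(b)+\omega$.
  \end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:proj}]
  A \emph{chart} of dimension $r$ is a set $\varphi(R\cap\Z^r)$, where
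  $R\subset\R^r$ is a rational polytope and $\varphi$ is an integer affine map
  that is injective on $R\cap\Z^r$.  Strict inequalities may be used in~$R$,
  since on lattice points they can be replaced by weak ones.  The intersection
  of two charts is a chart: take the pairs $(\xi,\xi')\in R\times R'$ with
  $\varphi(\xi)=\varphi'(\xi')$.  A partition into charts \emph{decides} a
  set~$S$ if every chart is contained in~$S$ or disjoint from it, and is marked
  accordingly.

  \smallbreak
  \emph{Claim.}  Let $d$ and $l$ be fixed.  Given rational polytopes
  $P\subset\R^{d+l}$ and $B\subset\R^d$, we can compute in polynomial time a
  partition of $B\cap\Z^d$ into charts of bounded dimension that decides the
  integer projection $S$ of~$P$.

  \smallbreak
  We use induction on~$l$, for all~$d$.  If $l=0$, we take $B\cap P$ and split
  the other points of~$B$ according to the first inequality of~$P$ that they
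  violate.

  Let $l\geq1$, and write $P=\{\,(y,x):Ax\leq b-A'y\,\}$.  The real projection
  $\bar P\subset\R^d$ of $P$ can be computed in polynomial time.  The points of
  $B$ outside $\bar P$ are not in~$S$, and we split them as before.  We apply
  Theorem~\ref{th:es} to the image of $B\cap\bar P$ under $y\mapsto b-A'y$.
  This partitions $B\cap\bar P$ into polynomially many partially open
  polytopes~$Y$, each with a primitive vector~$c$ and an affine function
  $\beta(y)$.

  Fix one such~$Y$.  After a unimodular change of the variables~$x$, we may
  assume that $\langle c,x\rangle=x_1$.  Let $S'\subset\Z^{d+1}$ be the integer
  projection of~$P$ that keeps $y$ and~$x_1$.  For $y\in Y\cap\Z^d$,
  Theorem~\ref{th:es} says that
  \begin{equation}
    \label{eq:window}
    y\in S\quad\Longleftrightarrow\quad
    (y,\ceil{\beta(y)}+j)\in S'\text{ for some }j\in\{0,\dots,\omega\}.
  \end{equation}
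  Choose a cube of polynomial encoding length that contains all the points
  $(y,\ceil{\beta(y)}+j)$.  By induction, its lattice points have a partition
  into charts that decides~$S'$.  For each tuple $(W_0,\dots,W_\omega)$ of these
  charts, with $W_j=\varphi_j(R_j\cap\Z^{r_j})$, consider the set
  \[
    \{\,y\in Y\cap\Z^d:(y,\ceil{\beta(y)}+j)\in W_j
    \text{ for }j=0,\dots,\omega\,\}.
  \]
  These polynomially many sets partition $Y\cap\Z^d$.  By~\eqref{eq:window},
  such a set is contained in $S$ if some $W_j$ is marked as a subset of~$S'$,
  and it is disjoint from $S$ otherwise.  It is the image, under projection
  to~$y$, of the integer solutions $(y,\tau,\xi_0,\dots,\xi_\omega)$ of
  \[
    y\in Y,\qquad\beta(y)\leq\tau<\beta(y)+1,\qquad
    \xi_j\in R_j,\quad\varphi_j(\xi_j)=(y,\tau+j)\quad(0\leq j\leq\omega).
  \]
  Here $y$ determines $\tau$ and all the~$\xi_j$.  So the set is a chart of
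  bounded dimension, and the claim is proved.

  \smallbreak
  Now let $B$ be a cube that contains $S_1,\dots,S_s$.  The common refinement of
  the $s$ partitions given by the claim consists of polynomially many charts of
  bounded dimension, and it decides the set~$S$ of the theorem.  For each chart
  $\varphi(R\cap\Z^r)$ contained in~$S$, we partition $R\cap\Z^r$ by
  Theorem~\ref{th:main}(ii) and apply~$\varphi$.
\end{proof}

The sets in the next corollary are standard examples of such Boolean
combinations \citep[compare][]{bw}.  For~(iv), let $A$ be an integer
$(d+1)\times d$ matrix whose rows $A_i$ positively span~$\R^d$.  A nonzero
$h\in\Z^d$ is a \emph{neighbor of the origin}, in the sense of Scarf, if no
$x\in\Z^d$ satisfies $A_ix<\max(0,A_ih)$ for all~$i$.

\begin{corollary}
  \label{cor:examples}
  Let $d$ and $l$ be fixed.  Each of the following sets can be partitioned, in
  polynomial time, into proper generalized arithmetic progressions of bounded
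  rank:
  \begin{enumerate}[\rm(i)]
  \item the set of positive integers that are not nonnegative integer
    combinations of given positive integers $a_1,\dots,a_d$ with greatest common
    divisor~$1$;
  \item the Hilbert basis of a pointed rational cone in $\R^d$;
  \item for a rational polytope $P\subset\R^{d+l}$, the set of lattice points
    $(y,x)\in P$ such that $x$ is the lexicographically smallest integer vector
    with $(y,x)\in P$;
  \item the set of neighbors of the origin for the matrix~$A$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  \emph{Part (i).}  All these integers are less than $\max_ia_i^2$, and the
  representable integers in this range form an integer projection.

  \emph{Part (ii).}  Choose $c\in\Z^d$ positive on the cone minus the origin.
  Let $\gamma$ be $d$ times the largest value of $c$ on a primitive generator of
  an extreme ray.  Let $Z$ be the set of lattice points $x$ of the cone with
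  $1\leq\langle c,x\rangle\leq\gamma$.  The Hilbert basis is
  $Z\setminus(Z+Z)$, and $Z+Z$ is an integer projection.

  \emph{Part (iii).}  For each $j=1,\dots,l$, remove from $P\cap\Z^{d+l}$ the
  points $(y,x)$ for which there is a lattice point $(y,x')\in P$ with
  $x'_i=x_i$ for $i<j$ and $x'_j\leq x_j-1$.

  \emph{Part (iv).}  Choose $\pi\in\Z^{d+1}$ with positive entries and
  $\pi^\top A=0$.  For $b\geq0$, the simplex $\{\,x:Ax\leq b\,\}$ is a translate
  of $\langle\pi,b\rangle$ times a fixed full-dimensional simplex.  It has an
  interior lattice point as soon as $\langle\pi,b\rangle$ exceeds a bound of
  polynomial encoding length.  Hence all the numbers $A_ih$ are bounded above
  for a neighbor~$h$, and all neighbors lie in a cube of polynomial encoding
  length.  From this cube we remove the origin and $2^{d+1}$ integer
  projections, one for each way of choosing, for every~$i$, either
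  $A_ix\leq-1$ or $A_ix\leq A_ih-1$.
\end{proof}

Part~(iii) solves parametric integer programs in closed form.  On each of
polynomially many pieces, the parameter $y$ and the optimal solution $x$ are
affine functions of the same indices $0\leq\xi_i\leq n_i$.

Regarding part~(iv), \citet{sw} point out the lack of a structural description
of the neighbors in general dimension.  They record Lov\'asz's conjecture that
the neighbors are the lattice points of polynomially many lower-dimensional
polytopes, which \citet{shallcross} proved for $d=3$.  Part~(iv) gives a
description of polynomial size in every fixed dimension, with progressions in
place of polytopes.  This is a different statement, and we make no claim about
the conjecture itself.

\section*{Conclusions and future work}

In fixed dimension, the short formulas of Barvinok and of Barvinok and Woods
have bijective counterparts: the sets in question are disjoint unions of
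polynomially many progressions.  For polytopes, the number of pieces has the
optimal order in~$L$.  Theorem~\ref{th:proj} cannot be extended to nested
projections and complements unless $\mathrm P=\mathrm{NP}$, because the
corresponding decision problems are NP-hard in fixed dimension \citep{np}.

We have not implemented the algorithm, and the constants hidden in our bounds
grow very quickly with~$d$.  They come mainly from steps 3 and~4, where we
enumerate all patterns of violated inequalities and all residue classes.
Whether a more careful version can compete with the signed algorithms in
practice is open.  We also do not know whether the rank $2d-1$ is the smallest
for which polynomially many progressions suffice, nor what the optimal exponent
of~$L$ is in Theorem~\ref{th:main}(ii).

\end{document}
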